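# The rising Taylor bubble: existence, uniqueness, Garabedian's cone and a universal cusp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the classical problem of a long axisymmetric bubble rising steadily through an ideal liquid in a vertical tube, without surface tension. For every speed there is exactly one such bubble. Its tip is smooth below a critical speed, is Garabedian's cone at the critical speed, and is a cusp above it. At distance $s$ from its tip the cusp has radius asymptotic to $\frac2e\,s\exp\big(-\sqrt{\frac12\log\frac1s}\big)$, whatever the speed. We also construct downward-pointing cusps. This answers the existence question for axial cusps raised by Varvaruca and Weiss.

## 1. Introduction

### The problem

We work in the frame of the bubble, with cylindrical coordinates $(r,z)$ in which **$z$ increases downward**. The tube has radius $1$ and gravity is $1/2$, so the speed $U$ is the Froude number based on the diameter. The velocity is $v=(v_r,v_z)=(-\psi_z,\psi_r)/r$. Subscripts on $v$ denote components.

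**Definition.** A *Taylor bubble of speed $U>0$* is a pair $(A,\psi)$ of the following kind. The air region $A\subset[0,1)\times\mathbb R$ is closed. It is bounded by a half-axis $\{r=0,\ z\ge z_0\}$ and by a simple curve $\Gamma$ which starts at the *tip* $(0,z_0)$ and is otherwise a $C^1$ curve in $0<r<1$. The function $\psi$ is bounded and continuous on $[0,1]\times\mathbb R$, vanishes on $A$ and on the axis, and equals $U/2$ on $r=1$. The velocity extends continuously to the closure of the liquid region $\Omega=((0,1)\times\mathbb R)\setminus A$, and
$$\psi_{rr}-\psi_r/r+\psi_{zz}=0\ \text{ in }\Omega,\qquad |v|^2=z\ \text{ on }\Gamma. \tag{1.1}$$
For large $z$ the liquid is a freely falling film: $\Gamma$ is a graph $r=R(z)$ with
$$(1-R(z)^2)\sqrt z\to U\qquad(z\to+\infty). \tag{1.2}$$

The maximum principle holds for bounded solutions in subdomains of the strip, because $z^2-r^2\log r$ is a nonnegative solution tending to infinity. Hence $0\le\psi\le Ur^2/2$. Separation of variables then gives $v\to Ue_z$ as $z\to-\infty$.

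Following Weinstein, we regard $w=\psi/r^2$ as a function of $(x,z)\in\mathbb R^4\times\mathbb R$, with $r=|x|$. It is harmonic where it is positive, and
$$v=(-rw_z,\ 2w+rw_r),\qquad |\nabla w|=\sqrt z/r\ \text{ on }\Gamma .$$

Let $\rho$ be the distance from the origin and $\alpha$ the angle from the upward axis. *Garabedian's cone* [10] is the solution of (1.1) given by
$$w_G=c_G\,\rho^{1/2}P_{3/2}'(\cos\alpha)\ \text{ for }\alpha<\alpha_G,\qquad w_G=0\ \text{ on }K=\{\alpha\ge\alpha_G\}.$$
Here $P_{3/2}$ is the Legendre function, $\alpha_G\approx114.8^\circ$ is the first zero of $P_{3/2}'(\cos\alpha)$, and $c_G>0$ is fixed by the boundary condition.

### Previous results

The problem goes back to Dumitrescu [7] and Davies and Taylor [4], who gave approximate solutions. Garabedian [9] argued, for the plane analogue, that the equations do not determine the speed. He later proposed $w_G$ as the tip of a pointed bubble [10]. Computations by Vanden-Broeck [14] and by Doak and Vanden-Broeck [5] indicate smooth bubbles below a critical speed, a pointed bubble at that speed, and cusped bubbles above it. I know of no previous proof of this picture, or of existence or uniqueness for the axisymmetric problem.

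The rigorous theory of such tips has been local and conditional. Varvaruca and Weiss [15] classified the possible singularities under a growth assumption on the velocity. On the axis they found Garabedian's cone or a horizontal point at a stagnation point, and a vertical cusp elsewhere. They wrote: "We do at present not have an existence proof for the cusps suggested here." Their classification has been extended to rotational and to compressible flows [6]. These works do not show that the cusps occur, and give no rate for them.

### New results

**Theorem 1.** *For every $U>0$ there is exactly one Taylor bubble of speed $U$. It has the form $A=\{z\ge z_0,\ r\le R(z)\}$, with $R$ continuous and strictly increasing, and $\Gamma$ is analytic away from the tip. The bubbles are nested and depend continuously on $U$. There is $U_c\in(0,\infty)$ with the following properties.*

*(a) If $U<U_c$, then $z_0=0$ and the surface of the bubble is $C^\infty$ at the tip. For some $\kappa>0$ it is given by $z=\kappa^2r^2+O(r^4)$, and $v=\kappa(r,-2z)+O(\rho^2)$.*

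*(b) If $U=U_c$, then $z_0=0$, the rescalings $\lambda^{-1/2}w(\lambda\,\cdot)$ converge to $w_G$ as $\lambda\to0$, and $R'(0+)=\tan(\pi-\alpha_G)$.*

*(c) If $U>U_c$, then $z_0>0$ and the tip is a cusp. As $s\downarrow0$,*
$$R(z_0+s)\sim\frac2e\,s\,\exp\Big(-\sqrt{\tfrac12\log\tfrac1s}\Big),\qquad R'(z_0+s)\sim\frac{R(z_0+s)}s. \tag{1.3}$$

The law (1.3) contains no parameter of the flow. These cusps point upward. The downward-pointing cusps suggested in [15] also exist.

**Theorem 2.** *There is a solution of (1.1) with bounded velocity near a point $(0,z_0)$, $z_0>0$, whose free boundary is a single curve, analytic off the axis and ending at $(0,z_0)$. The air lies between this curve and the axis, and along the curve $z<z_0$ and $r/(z_0-z)\to0$.*

We prove the rate (1.3) only for Taylor bubbles, and we do not treat the selection of one speed by surface tension.

The construction uses the variational method of Alt, Caffarelli and Friedman [1, 2]. The sliding arguments are in the tradition of Lavrentiev, Gilbarg and Serrin. The cusp is analysed by evaluating a Newtonian potential on the axis. Related potential methods were used at infinity by Eberle, Figalli and Weiss [8], and by Li, Lin, Weiss and Xie [13] for the Levinson cavity.

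## 2. Construction

### 2.1 Tools

Consider local minimizers $w\ge0$ of
$$J(w)=\iint\big(r^3|\nabla w|^2+r\,z_+\chi_{\{w>0\}}\big)\,dr\,dz .$$
Away from the axis this is a planar one-phase problem. We use its standard theory [1, 2], together with [12] for analyticity, in the following scale-invariant form. Let $X=(r,z)$ and $0<s\le r/8$, and suppose that the planar disc $D_{4s}(X)$ lies in the domain.

- **(A1)** In $r>0$, $w$ is continuous, subharmonic in $\mathbb R^5$, and harmonic where positive. If $w$ vanishes somewhere in $D_s(X)$, then $|\nabla w|\le C\sqrt{|z|+s}/r$ in $D_{2s}(X)$.
- **(A2)** If also $s\le z/8$ and $w\le cs\sqrt z/r$ in $D_s(X)$, then $w=0$ in $D_{s/2}(X)$.
- **(A3)** In $\{r>0,z>0\}$ the free boundary $\Gamma$ is locally an analytic arc, $w$ is smooth up to it, and $|\nabla w|=\sqrt z/r$ on it. If $X\in\Gamma$ and $s\le z/8$, then $rw(X+s\,\cdot)/(s\sqrt z)$ and its free boundary satisfy universal $C^k$ bounds in a disc of universal radius.
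- **(A4)** Locally uniform limits of local minimizers are local minimizers, and in $\{r>0,z>0\}$ the free boundaries converge smoothly.

We write $B_s$ for balls in $\mathbb R^5$, $d\ell$ for arclength in the $(r,z)$-plane, and
$$p_r(t)=\frac{r^2}{2(r^2+t^2)^{3/2}}=\frac12\frac{d^2}{dt^2}\sqrt{r^2+t^2},\qquad\int_{\mathbb R}p_r=1 .$$

**Lemma 3.** *Let $w$ be a bounded local minimizer in $B_{2s}(O)$, where $O=(0,z_*)$ and $z_*\ge0$. Suppose that $\Gamma\subset\{z>0\}$ and that $\Gamma$ has length at most $Ms$.*

*(i) We have $w=h-\mathcal N$, where $h\ge0$ is harmonic and $\mathcal N$ is the Newtonian potential of the surface density $\sqrt z/r$ on the free boundary in $\mathbb R^5$. On the axis,*
$$2\mathcal N(0,\zeta)=\int_\Gamma p_r(z-\zeta)\sqrt z\,d\ell<\infty .$$

*(ii) If $w$ vanishes near the segment $\{r=0,\ z_*<z<z_*+s\}$, then $w\le CM\sqrt{z_*+s}$ in $B_s(O)$.*

*(iii) If $z_*>0$ and $\Gamma$ is a curve ending at $O$, then $r/|X-O|\to0$ as $X\to O$ along $\Gamma$.*

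*Proof.* The axis is polar in $\mathbb R^5$. So $w$ extends across it as a bounded subharmonic function, and its Riesz measure does not charge the axis. The Riesz decomposition and (A3) give (i), since the Newtonian kernel is $(8\pi^2|X|^3)^{-1}$ and $|S^3|=2\pi^2$.

In (ii) we have $h=\mathcal N$ on the segment. Since $\int p_r=1$, the mean of $h$ there is at most $\frac12M\sqrt{z_*+2s}$. Harnack's inequality and $w\le h$ give the claim.

In (iii) the integral $\int_\Gamma r^2|X-O|^{-3}d\ell$ converges near $O$. A point with $r\ge\delta|X-O|$ lies on an arc of length $\delta|X-O|/2$ that contributes at least $c\delta^3$. Such points therefore cannot accumulate at $O$. ∎

### 2.2 The minimizer

Call $w(r,z)$ admissible if it is $H^1$ on bounded parts of the cylinder $\{r<1\}\subset\mathbb R^5$, $0\le w\le U/2$, and $w=U/2$ on $r=1$. Define $v$ from $w$ as above, write $\chi=\chi_{\{w>0\}}$, and put
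$$j_w(z)=\int_0^1\big(r^3|\nabla w|^2+rz_+\chi\big)dr-\big(U\sqrt{z_+}-U^2/2\big)\mathbf 1_{z>0}.$$
We have $\int_0^1|v|^2r\,dr=\int_0^1r^3|\nabla w|^2dr+U^2/2$ and $\int_0^1v_z\,r\,dr=U/2$. Hence
$$j_w(z)=\int_0^1|v-\sqrt z\,\chi e_z|^2\,r\,dr\qquad(z>0). \tag{2.1}$$
In particular $j_w\ge0$ on $\mathbb R$.

We minimize $\int_{\mathbb R}j_w$. The trial function $\psi=\frac12\big(U-\max(U,\sqrt{z_+})(1-r^2)\big)_+$ has finite energy, locally bounded in $U$. Indeed its density $j$ vanishes for $z<0$, has a logarithmic singularity at $z=U^2$, and is $O(z^{-5/2})$ at infinity. Lower semicontinuity on bounded slabs now gives a minimizer. Every minimizer is a local minimizer of $J$, and is harmonic and positive in $z<0$.

**Proposition 4.** *The minimizer $w=w_U$ is unique, and $w_z\le0\le w_r$. Its zero set in $r>0$ is $\{z\ge z_0,\ 0<r\le R(z)\}$, where $z_0\ge0$. The function $R<1$ is continuous and strictly increasing on $[z_0,\infty)$, satisfies (1.2), and has $R(z_0)=0$. The curve $\Gamma$ is analytic off the axis. With an absolute constant $C$,*
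$$w+|v|\le C\sqrt{z_0+d}\qquad\text{at distance }d\le\tfrac14\text{ from the tip.} \tag{2.2}$$

*Proof.* Let $w,w'$ be minimizers and put $w^\tau(r,z)=w(r,z+\tau)$ for $\tau>0$. Let $w_1$ be $\min(w^\tau,w')$ translated back, and let $w_2=\max(w^\tau,w')$. Then
$$j_{w_1}(z+\tau)+j_{w_2}(z)=j_w(z+\tau)+j_{w'}(z)-\big((z+\tau)_+-z_+\big)\int_0^1\chi_{\{w^\tau>0=w'\}}\,r\,dr .$$
Integrate in $z$ and recall that $w'>0$ in $z<0$. It follows that $\{w^\tau>0=w'\}$ is null and that $w_2$ is a minimizer. Two minimizers with the same positivity set coincide, by strict convexity of the Dirichlet integral. So $w_2=w'$, that is, $w^\tau\le w'$. This gives $w_z\le0$ and, on letting $\tau\to0$, uniqueness.

Next replace $U/2-w$ by its symmetric decreasing rearrangement in $x\in\mathbb R^4$, for each $z$. This does not increase the Dirichlet integral on any slab [3]. It does not increase $\int\chi\,|x|^{-2}dx$ either, because the zero set becomes a centred ball. By uniqueness, $w_r\ge0$.

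The zero set in $r>0$ is therefore $\{0<r\le R(z)\}$, with $R$ nondecreasing and $R=0$ for $z<0$. The boundary condition forces $R<1$. By (2.1) and the Cauchy–Schwarz inequality,
$$|U-\sqrt z\,(1-R^2)|^2\le2j_w(z).$$
Since $j_w\in L^1$ and $R$ is monotone, (1.2) follows.

Suppose $R(0)>0$. Then (A1) gives $w=O(|z|^{3/2})$ on the line $r=R(0)/2$, which contradicts Hopf's lemma in $z<0$. So the part of $\Gamma$ off the axis lies in $z>0$, and by (A3) it is a connected analytic curve. It contains no horizontal or vertical segment, since otherwise it would be straight. This gives the stated properties of $R$.

A monotone curve has length at most $4s$ within distance $2s$ of its endpoint. So Lemma 3(ii) bounds $w$ as in (2.2). To bound $r|\nabla w|$ at $X$, use (A1) if $D_{r/8}(X)$ meets the zero set, and the interior gradient estimate otherwise. ∎

To see that $w_U$ defines a Taylor bubble, it remains to prove that $v$ is continuous at the tip. If $z_0=0$, this follows from (2.2). The case $z_0>0$ is treated next.

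## 3. The cusp

**Proposition 5.** *If $z_0>0$, then $v$ is continuous at the tip and (1.3) holds.*

In this section we move the origin to the tip and divide $w$ by $\sqrt{z_0}$. The speed on $\Gamma$ becomes
$$q=(1+z/z_0)^{1/2}=1+\gamma z+O(z^2),\qquad\gamma>0 .$$
By Lemma 3(iii) we can fix a small ball in which $r\le z/2$ on $\Gamma$. Curve integrals are taken over the part of $\Gamma$ in this ball. Put $d\varphi=q\,d\ell$, $\rho_\zeta=\sqrt{r^2+(z-\zeta)^2}$ and $\rho=\rho_0$. Lemma 3(i) gives
$$2w(0,\zeta)=g(\zeta)-m(\zeta),\qquad m(\zeta)=\int\frac{r^2}{2\rho_\zeta^3}\,d\varphi ,$$
with $g$ smooth. For small $\zeta>0$ we have $m=g$. As $\zeta\uparrow0$, $2w(0,\zeta)$ decreases to $v_0:=g(0)-m(0)$.

Let $\theta(z)\in[0,\pi/2]$ be the angle between $\Gamma$ and the vertical. Define
$$a(\lambda)=\frac{R(\lambda)^2}{\lambda^2},\qquad b(\lambda)=\int_{z<\lambda}\frac{r^2}{\rho^3}\,d\varphi,\qquad\Theta(\lambda)=\sup_{0<z\le\lambda}\theta(z).$$
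Both $a$ and $b$ tend to $0$. Limits are taken as $\lambda\to0$, and omitted arguments equal $\lambda$.

### Step 1. An integral identity

Multiply $m(\zeta)-m(0)=v_0+g'(0)\zeta+O(\zeta^2)$ by $2(\lambda-\zeta)$ and integrate over $(0,\lambda)$. The kernel that appears is
$$\int_0^\lambda(\lambda-\zeta)\,r^2(\rho_\zeta^{-3}-\rho^{-3})\,d\zeta=2(\lambda-z)_++n_\lambda, \tag{3.1}$$
where
$$n_\lambda=(\rho_\lambda-|z-\lambda|)-(\rho-z)-\lambda\Big(1-\frac z\rho\Big)-\frac{\lambda^2r^2}{2\rho^3}.$$
Put $E=2\lambda^{-2}\int(\lambda-z)_+\,q\,(d\ell-dz)\ge0$. We obtain
$$E+\lambda^{-2}\int n_\lambda\,d\varphi=v_0-1+\tfrac13(g'(0)-\gamma)\lambda+O(\lambda^2). \tag{3.2}$$

Define
$$T=\lambda^{-2}\int_{\lambda/2<z<2\lambda}(\rho_\lambda-|z-\lambda|)\,d\varphi,\qquad F=\lambda^{-2}\int_{z>2\lambda}n_\lambda\,d\varphi .$$
For $z<2\lambda$, the second and third terms of $n_\lambda$ are $O(\lambda zr^2/\rho^3)$. The same holds for the first term when $z<\lambda/2$. For $z>2\lambda$ we use (3.1). This gives
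$$\lambda^{-2}\int n_\lambda\,d\varphi=T-\tfrac12b(2\lambda)+F+O\Big(\frac1\lambda\int_0^{2\lambda}z\,db\Big),\qquad0\le F\le C\lambda\int_{z>2\lambda}\frac{db}z. \tag{3.3}$$
Since $d\ell-dz\le dr$, both $E$ and $T$ are $O(R(2\lambda)/\lambda)$. So the left side of (3.2) tends to $0$, and $v_0=1$.

### Step 2. The function $b$ is slowly varying

The inequality $2w(0,-\lambda/3)\ge v_0$ gives
$$\tfrac13g'(0)\lambda\le m(0)-m(-\lambda/3)+O(\lambda^2).$$
At points of $\Gamma$ with $z>2\lambda$, the function $k(\zeta)=r^2\rho_\zeta^{-3}$ is convex on $[-\lambda,\lambda]$. By (3.1),
$$\tfrac12\big(k(0)-k(-\lambda/3)\big)\le\tfrac16\lambda k'(0)\le\lambda^{-2}n_\lambda .$$
Hence $m(0)-m(-\lambda/3)\le\frac12b(2\lambda)+F$. When we insert this into (3.2) and (3.3), $F$ cancels. Since $\gamma>0$, we get
$$E+T+\lambda\le Cb(2\lambda). \tag{3.4}$$

Monotonicity of $R$ gives
$$T\ge\int_0^1(\sqrt{a+t^2}-t)\,dt\ge\tfrac14a\log(1/a),\qquad b(\lambda)-b(\lambda/2)\le Ca .$$
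Therefore $b(\lambda)-b(\lambda/2)=o(b(2\lambda))$. So the ratios $x_i=b(2^{-i-1})/b(2^{-i})$ satisfy $1-x_i\le o(1)/x_{i-1}$. By (3.4), $b(\lambda)\ge c\lambda$, so $x_i\ge1/3$ infinitely often. The recursion then forces $x_i\to1$.

Thus $b$ is slowly varying, that is, $b(\lambda x)/b(\lambda)\to1$ for every $x>0$. It follows that $b(\lambda)=\lambda^{o(1)}$ and that $b(\lambda x)/b(\lambda)\le C\max(x,1/x)^{1/2}$. Summing over dyadic intervals, we see that $F$ and the error term in (3.3) are $o(b)$. Consequently
$$E+T\sim\tfrac12b,\qquad a\le Ca_*,\qquad\text{where }a_*:=\frac b{\log(1/b)}. \tag{3.5}$$

### Step 3. The slope tends to zero

Rescale so that $(0,\lambda)$ is the origin and $R(\lambda)$ is the unit of length. In this step $r,z,\rho_\zeta$ refer to the new coordinates. Fix $L>N\ge2$, and let $\Gamma'$ be the arc $-L\le z\le N$.

We have $\int_{\Gamma'}p_r(z)\,d\ell\le m(\lambda)\le C$, and $p_r(z)\ge c/r$ when $|z|\le r$. So $r\le CN$ on $\Gamma'$.

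In the original coordinates $\Gamma'$ shrinks to the tip. By Fatou's lemma, the rest of $\Gamma$ contributes at least $m(0)-o(1)$ to $m$ at the axis points beside $\Gamma'$. At those points $m=g=1+m(0)+o(1)$. Hence
$$\int_{\Gamma'}p_r(z-\zeta)\,d\ell\le1+o(1)\qquad\text{uniformly for }-L\le\zeta\le0 .$$
Let $\eta(\zeta)=(1+\zeta/L)\mathbf 1_{(-L,0)}(\zeta)$ and $H(r,z)=(p_r*\eta)(z)$. Then $\int_{\Gamma'}H\,d\ell\le L/2+o(1)$. Explicitly,
$$H=\eta(z)+\frac{\operatorname{sgn}z}2\Big(1-\frac{|z|}\rho\Big)+\frac{(\rho_{-L}-|z+L|)-(\rho-|z|)}{2L}.$$

The quantity $1-|z|/\rho$ increases with $r$. On $\Gamma'$ we have $r\ge1$ for $z>0$ and $r\le1$ for $z<0$. So the $dz$-integral of the middle term is at least $-1/(4N)$. The $dz$-integral of the last term is at least $-CN^2L^{-1}\log L$. Therefore
$$\int_{\Gamma'}H\,(1-\cos\theta)\,d\ell\le\frac1{4N}+\frac{CN^2\log L}L+o(1).$$
Near $(1,0)$ we have $H\ge c>0$, independently of $L$, and the curvature of $\Gamma'$ is bounded by (A3). Let $\lambda\to0$, then $L\to\infty$, then $N\to\infty$. We conclude that $\theta(\lambda)\to0$, and hence $\Theta\to0$.

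### Step 4. The velocity

We return to coordinates centred at the tip and write
$$2w-1=(2h-g(0))+(m(0)-2\mathcal N).$$
Consider a point with $\lambda/8<\rho<8\lambda$ and $r\ge2R(16\lambda)$. The first bracket is $O(\lambda)$. In the second, the part $z<16\lambda$ of $\Gamma$ contributes $O(b\lambda^3/r^3)$, and the rest contributes $O(\lambda\int_{z>16\lambda}db/z)=O(b)$. Interior gradient estimates now give
$$|v-e_z|\le Cb\,(\lambda/r)^3\qquad\text{for }\lambda/6<\rho<6\lambda ,$$
provided $r\ge4R(16\lambda)$. The same bound holds in the rest of the liquid in this shell, because there $v$ is bounded and $r^2\le Cb\lambda^2$.

The function $V=v_z-1$ is harmonic in the liquid in physical space $\mathbb R^3$. On the part of $\Gamma$ in the shell,
$$|V|=|q\cos\theta-1|\le M_\lambda:=C(\lambda+\Theta(8\lambda)^2).$$
So $(|V|-M_\lambda)_+$, extended by zero into the air, is subharmonic in the three-dimensional shell. A nonnegative subharmonic function is locally bounded by a constant times its $L^p$ mean, for every $p>0$ [11, Theorem 9.20]. We take $p=1/2$ and note that $r^{-3/2}$ is locally integrable in $\mathbb R^3$. This gives
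$$|V|\le C\mu\quad\text{in the liquid for }\lambda/4\le\rho\le4\lambda,\qquad\mu:=b+\Theta(8\lambda)^2\to0. \tag{3.6}$$
The same argument, applied to each Cartesian component, gives $|v-e_z|\le C(b+\Theta(8\lambda))$. Thus $v$ is continuous at the tip.

### Step 5. The sharp slope

Put $R_1=R(\lambda)$, $\omega=\mu^{-1/4}R_1$ and $\nu=\mu/\log(1/\mu)$. Then $\omega=o(\lambda)$ by (3.5). Also $R\le\frac32R_1$ for $z\le\lambda+2\omega$, because $\omega\,\Theta(8\lambda)=o(R_1)$.

For $\lambda/2-\omega\le z\le\lambda+\omega$, define
$$u(z)=\psi(2R_1,z)-2R_1^2=-\tfrac12R(z)^2+O(\mu R_1^2).$$
The second equality follows from $\psi_r=r(1+V)$. At $r=2R_1$ we have $u'=-rv_r$ and $u''=-r\,\partial_rV$. So $|u''|\le C\mu$, by (3.6).

Let a bar denote convolution in $z$ with an even mollifier supported in $[-\omega,\omega]$. For $2R_1\le r\le\omega$ and $\lambda/2\le z\le\lambda$, harmonicity gives $|\partial_r(r\partial_r\bar V)|\le C\mu r/\omega^2$. Hence
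$$r\,\partial_r\bar V=-\bar u''+O(\mu r^2/\omega^2).$$
Divide by $r$ and integrate from $2R_1$ to $\omega$. This yields $|\bar u''|\log(\omega/2R_1)\le C\mu$. Thus, on $[\lambda/2,\lambda]$,
$$|\bar u''|\le C\nu,\qquad\bar u=-\tfrac12R^2+O(\mu^{1/2}R_1^2). \tag{3.7}$$

On the segment $z=\lambda$, $R_1<r<2R_1$, we have by (A3) and (3.6)
$$|\partial_r(rv_r)|=r|\partial_zV|\le C\min\Big(1,\frac{\mu R_1}{r-R_1}\Big).$$
Integrating in $r$, and using $|\bar u'-u'|\le C\mu\omega$, we get
$$-\bar u'(\lambda)=R_1\big(q\sin\theta(\lambda)+O(\mu^{3/4})\big). \tag{3.8}$$

Interpolation in (3.7) gives $|\bar u'(\lambda)|\le C(R_1^2/\lambda+R_1\sqrt\nu)$. Since $a\le Ca_*\le C\nu$, it follows that $\theta(\lambda)^2\le C\nu$. As $\nu$ is nondecreasing in $\lambda$, also $\Theta^2\le C\nu$.

The ratio $\xi=\Theta^2/b$ therefore satisfies $\xi(\lambda)\le o(1)(1+\xi(8\lambda))$, so it is bounded. Hence $\mu\le Cb$, and
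$$\nu+\Theta^2+E\le Ca_* .$$

On $[\lambda/2,2\lambda]$ we now have $|(R^2)'|\le Ca_*\lambda$ and $d\varphi=(1+O(a_*))\,dz$. Replacing $R(z)$ by $R_1$ thus changes $\rho_\lambda$ by $O(a_*\lambda)$. Moreover, for fixed $\sigma>0$,
$$\int_{-\sigma}^\sigma(\sqrt{a+t^2}-|t|)\,dt=a\Big(\frac12+\log\frac{2\sigma}{\sqrt a}+o(1)\Big). \tag{3.9}$$
So $T=\frac12a\log(1/a)+O(a_*)$, and (3.5) gives $a\sim a_*$. In particular $a$ is slowly varying.

By (3.7), the functions $x\mapsto\bar u(\lambda x)/R_1^2$ converge uniformly to $-x^2/2$ on $[\frac12,1]$ and have bounded second derivatives. Their derivatives at $x=1$ therefore tend to $-1$. Since $\mu^{3/4}=o(\sqrt a)$, (3.8) gives
$$R'(\lambda)\sim R(\lambda)/\lambda. \tag{3.10}$$

### Step 6. The cusp law

We evaluate (3.2) up to $o(a)$. Its right side is $o(a)$, and $E\sim a/2$ by (3.10). The last term of $n_\lambda$, integrated over $z<\lambda$, contributes exactly $-b/2$.

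For the remaining terms, put $z=\lambda x$ and fix a small $\sigma>0$. On $|x-1|>\sigma$, the remaining part of $\lambda^{-2}n_\lambda\,d\varphi/a$ converges to
$$\frac12\Big(\frac1{1-x}-2-2x\Big)dx\quad(x<1),\qquad\frac{dx}{2x(x-1)}\quad(x>1).$$
By slow variation of $a$ and by (3.1), it is dominated by $C_\sigma\min(x^{-1/2},x^{-3/2})\,dx$. Here we discard the part of $\Gamma$ outside a fixed neighbourhood of the tip, which contributes $O(\lambda)$ to (3.2). The limit has integral $\log(1/\sigma)-\frac32+O(\sigma)$.

On $|x-1|<\sigma$, the contribution is (3.9) plus $O(\sigma a)+o(a)$. Adding all the terms and letting $\sigma\to0$, we obtain
$$b=a\Big(\log\frac4a-1+o(1)\Big). \tag{3.11}$$
The definition of $b$ also gives $\lambda b'=a(1+O(a))$.

Put $t=\log(1/\lambda)$ and $y=\log(4/a)-2$. Define $Y(t)>1$ by $b=4e^{-2}Ye^{-Y}$. By (3.11), $Y=y+o(1)$ and
$$\Big(1-\frac1Y\Big)\frac{dY}{dt}=\frac{\lambda b'}b=\frac1{Y+1+o(1)}.$$
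Thus $Y\,dY/dt=1+o(1/Y)$. Integrating gives $Y^2=2t+o(\sqrt t)$, and so $y=\sqrt{2t}+o(1)$. Since $R(\lambda)/\lambda=\frac2e\,e^{-y/2}$, this and (3.10) prove Proposition 5. ∎

## 4. Tips at a stagnation point

In this section $z_0=0$, and we write $\Gamma$ as $z=f(r)$.

**Lemma 6.** *As $\lambda\to0$, the functions $\lambda^{-1/2}w(\lambda\,\cdot)$ converge either to $w_G$ or to $0$, locally uniformly off the downward half-axis. In the first case $R'(0+)=\tan(\pi-\alpha_G)$. In the second case $f(r)=o(r)$.*

*Proof.* The solution is classical away from the tip and has bounded velocity near it. Integration by parts shows that it is stationary under domain variations tangent to the axis. So the monotonicity formula of Varvaruca and Weiss [15, Theorem 3.2] applies. With $D_s^+$ the half-disc about the origin, it states that
$$\mathcal M(s)=s^{-4}\int_{D_s^+}\Big(\frac{|\nabla\psi|^2}r+rz\chi\Big)dr\,dz-\frac52s^{-5}\int_{\rho=s}\frac{\psi^2}r\,d\ell$$
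satisfies
$$\mathcal M'(s)=2s^{-4}\int_{\rho=s}\frac1r\Big(\psi_\rho-\frac{5\psi}{2s}\Big)^2d\ell .$$
By (2.2), $\mathcal M$ is bounded and the rescalings are precompact. Every limit is therefore homogeneous of degree $1/2$.

A nonzero limit is monotone in $r$ and $z$, and harmonic in $z<0$. So its positivity set is a cone about the upward axis, in which it equals $c\rho^{1/2}P'_{3/2}(\cos\alpha)$. Positivity and continuity force the angle of this cone to be $\alpha_G$. Then (A3) and (A4) force $c=c_G$.

The set of limits is connected, so it is $\{0\}$ or $\{w_G\}$. The last two claims follow from (A4) and (A2) respectively. ∎

We call the tip *conical* in the first case and *flat* in the second.

**Proposition 7.** *A flat tip has the properties stated in Theorem 1(a).*

*Proof.* We work near the origin of $\mathbb R^5$, where the liquid is $\{z<f(|x|)\}$. We use two tools.

The first follows from Taylor expansion of the Poisson kernel.

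> **(P)** Let $d$ be harmonic in a half-ball in $\{z<0\}$ and continuous up to $z=0$. Suppose $d(x,0)=O(|x|^\beta)$, with $\beta>0$ not an integer. Then $d=H+O(\rho^\beta)$, where $H$ is a harmonic polynomial of degree less than $\beta$ that vanishes on $z=0$.

The second is a barrier. For $|x_0|=s$ small, let
$$\Sigma=\{|x-x_0|<s/2,\ -s<z<f(|x|)\},\qquad\Lambda=\frac{|x-x_0|^2}{s^2}+9t-4t^2,\quad t=\frac{f(2s)-z}s .$$
In $\Sigma$ the function $\Lambda$ is harmonic and nonnegative, and $|\nabla\Lambda|\le C/s$. On the part of $\partial\Sigma$ off the free boundary, $\Lambda\ge1/4$. For $z\ge0$ we have $\Lambda(x_0,z)\le9f(2s)/s$.

*Step 1: $f$ is comparable to $r^2$.* Comparison with $\Lambda$ gives the first inequality below. The second follows from (A2) at $(s,f(s))$ with radius $f(s)/8$, and from the monotonicity of $w$:
$$w(s,0)\le C\frac{f(2s)}s\sup_{B_{3s}}w,\qquad f(s)^{3/2}\le Cs\,w(2s,0). \tag{4.1}$$

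Since $f=o(r)$, we may compare $w$ with a positive homogeneous harmonic function in a cone slightly larger than a half-space. This gives $w=O(\rho^{9/10})$. By (4.1), $f(s)=O(s^{19/15})$, and then $w(s,0)=O(s^{7/6})$. So (P) gives $w=-\kappa z+O(\rho^{7/6})$ in $z\le0$. By Hopf's lemma, $w\ge c|z|$ there, so $\kappa>0$.

Now $w=O(\rho)$. By (4.1), $\phi(s)=f(s)/s^2$ satisfies $\phi(s)\le C\phi(4s)^{2/3}$, so $\phi$ is bounded. Then $w(s,0)=O(s^2)$, and (P) gives
$$w=-\kappa z+O(\rho^{3/2})\quad\text{in the liquid.} \tag{4.2}$$
By (A1), $cf(s)\le w(s,-f(s))\le Cf(s)^{3/2}/s$. So $f$ is comparable to $r^2$, and $|\nabla w|=\sqrt f/r$ is comparable to $1$ on $\Gamma$.

*Step 2: expansion to all orders.* Let $Q=-\kappa z+O(\rho^2)$ be an axisymmetric harmonic polynomial. Near $0$ its zero set is an even analytic graph $z=f_Q(r)$. Analytic division gives
$$z-r^2|\nabla Q|^2=\epsilon_Q(r)-GQ,$$
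where $G$ is analytic with $G(0)=1/\kappa$, and $\epsilon_Q$ is even and analytic. Adding to $Q$ a homogeneous harmonic polynomial $H$ of degree $k\ge2$ changes $\epsilon_Q$ by $H(r,0)/\kappa+O(r^{k+1})$.

We claim that for each $k\ge2$ there is $Q$ such that
$$d:=w-Q=O(\rho^{k-1/2})\ \text{ in the liquid},\qquad\epsilon_Q=O(r^k). \tag{4.3}$$
For $k=2$ this is (4.2). Assume it for some $k$. We may arrange that $\epsilon_Q=O(r^{k+1})$. For odd $k$ this is automatic, and for even $k$ we add a suitable $H$ of degree $k$.

On $\Gamma$ we have $Q=-d$ and $z=r^2|\nabla w|^2$. Hence
$$Gd-r^2\,\mathbf b\cdot\nabla d=-\epsilon_Q,\qquad\mathbf b=\nabla w+\nabla Q. \tag{4.4}$$
The field $\mathbf b$ is bounded. It points into the liquid, because $Q_zw_z\ge0$ and $Q_r=O(r)$ give $\mathbf b\cdot\nabla w\ge c-Cr>0$.

Consider $\pm d-C_1s^{k-1/2}\Lambda-C_2s^{k+1/2}$ on $\overline\Sigma$. For large $C_1$, a positive maximum must be attained on the free boundary. At such a point the derivative along $\mathbf b$ is nonpositive. So (4.4) gives $\pm d\le C(1+C_1)s^{k+1/2}$ there, which is impossible for large $C_2$.

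Evaluating at $x=x_0$, we find $d=O(r^{k+1/2})$ for $0\le z\le f(r)$. Now (P) supplies an axisymmetric harmonic polynomial $H$, homogeneous of degree $k$ and vanishing on $z=0$, with $d-H=O(\rho^{k+1/2})$ in $z\le0$. For $0\le z\le f(r)$ we have $H=O(r^{k+1})$. So $Q+H$ satisfies (4.3) with $k+1$ in place of $k$.

*Step 3: smoothness.* By (4.3), $f-f_Q=O(r^{k-1/2})$. So $f$ has an asymptotic expansion to all orders in even powers of $r$, beginning with $\kappa^2r^2$. By (A3) at a scale comparable to $r^2$, on which $\Gamma$ is nearly horizontal, $|f^{(i)}(r)|\le C_ir^{2-2i}$.

Interpolation on $[r/2,r]$ between these two estimates shows that the expansion may be differentiated any number of times. Hence $f(|x|)$ is $C^\infty$. By Schauder theory, $w$ is smooth up to the tip, and the expansion of $v$ follows. ∎

## 5. Proof of Theorem 1

We now know that each $w_U$ defines a Taylor bubble $A_U$. In this section, interiors and boundaries of air regions are taken relative to the half-plane $r\ge0$.

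### Comparison

**Lemma 8.** *Any two Taylor bubbles with speeds $U_1<U_2$ satisfy $A_2\subset A_1$ and $w_1/U_1\le w_2/U_2$.*

*Proof.* By (1.2) there is $Z$ such that $(A_2\cap\{z\ge Z\})+\tau e_z$ lies in the interior of $A_1$ for every $\tau\ge0$. Also $A_2+\tau e_z\subset A_1$ for large $\tau$. Let $\tau\ge0$ be the least number for which this inclusion holds. The maximum principle gives
$$w_1(r,z)/U_1\le w_2(r,z-\tau)/U_2. \tag{5.1}$$

If $\tau>0$, the two boundaries touch at some point $(r,z)$. If $r>0$, we compare normal derivatives in (5.1). If $r=0$, the point is the tip of both bubbles, and we take the limit in (5.1) along the axis from above, where $2w=|v|$. In both cases
$$\sqrt z/U_1\le\sqrt{z-\tau}/U_2,$$
which is false. So $\tau=0$. ∎

### Continuity and uniqueness

For the minimizer, extend $R$ by $0$ to $z<z_0$ and put
$$S(z)=\int_{R(z)}^1(z+v_z^2-v_r^2)\,r\,dr .$$
The pressure $(z-|v|^2)/2$ vanishes on $\Gamma$, and $v$ is bounded near the tip. So the vertical momentum equation gives $S'=(1-R^2)/2$. Also $S-z/2\to U^2/2$ as $z\to-\infty$. By (2.1), $|S-U\sqrt z|\le j_w$ for $z>0$. Hence
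$$\Big|\frac{U^2}2+\frac12\int_0^Z(1-R_U^2)\,dz-U\sqrt Z\Big|\le j_{w_U}(Z).$$

Let $U<U'$ lie in a compact subset of $(0,\infty)$, and let $L>0$. Choose $Z\in[L,2L]$ with $j_{w_U}(Z)+j_{w_{U'}}(Z)\le C/L$. Since $R_{U'}\le R_U$, we get
$$0\le\frac12\int_0^L(R_U^2-R_{U'}^2)\,dz\le(U'-U)\sqrt{2L}+\frac CL .$$
As $L$ is arbitrary, $R_U$ depends continuously on $U$ in $L^1_{\rm loc}$. These functions are monotone and continuous, so the dependence is also locally uniform.

By (A1) and uniqueness for the Dirichlet problem, $w_U$ also depends continuously on $U$, locally uniformly off the half-axis $\{r=0,\ z\ge0\}$.

Now let $(A,\psi)$ be any Taylor bubble of speed $U$. By Lemma 8, $A_{U''}\subset A\subset A_{U'}$ whenever $U'<U<U''$. Continuity gives $A=A_U$, and the maximum principle gives $\psi=r^2w_U$. This proves uniqueness.

### The critical speed

Let $\mathcal C$ be the set of speeds with $z_0>0$, and $\mathcal F$ the set of speeds with a flat tip.

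*The set $\mathcal C$ is open and nonempty.* By (2.2) and Proposition 5, $U\notin\mathcal C$ if and only if
$$w_U(0,-s)\le C\sqrt s\qquad\text{for }0<s\le\tfrac14,$$
with the absolute constant of (2.2). This condition is closed in $U$. It fails for large $U$, because $w_U/U$ is nondecreasing in $U$.

*The set $\mathcal F$ is open and nonempty.* Consider the following condition on $U$:

> $(*)$ For some $s\le\frac12$, the set $K\cap\partial B_s$ lies in the interior of $A_U$, and $w_U<\frac12w_G$ on $\partial B_s\setminus K$.

By continuity, $(*)$ is an open condition. It holds for small $U$, by (A2) and $w_U\le U/2$. It holds for $U\in\mathcal F$, by Lemma 6. It remains to show that $(*)$ implies $U\in\mathcal F$.

First, $\partial_zw_G\le0$. Indeed, $-\partial_zw_G$ is harmonic and homogeneous of degree $-1/2$ in the liquid cone. Its angular part $\Phi$ solves $\Delta_{S^4}\Phi=\frac54\Phi$ and is positive on $\alpha=\alpha_G$. The maximum principle gives $\Phi\ge0$.

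Assume $(*)$, and let $\tau\ge0$ be the least number with $(K+\tau e_z)\cap\overline{B_s}\subset A_U$. The maximum principle gives
$$w_U\le\tfrac12w_G(\cdot-\tau e_z)\quad\text{in }B_s .$$
If $\tau>0$, the boundaries touch at a point, and by $(*)$ this point is not on $\partial B_s$. As in Lemma 8 we get $\sqrt z\le\frac12\sqrt{z-\tau}$, which is false. So $\tau=0$. Then $z_0=0$ and $w_U\le\frac12w_G$ near the tip, and Lemma 6 shows that the tip is flat.

*Conclusion.* Since $(0,\infty)$ is connected, some $U_c$ lies in neither $\mathcal C$ nor $\mathcal F$. Its tip is conical, which is (b).

If $U<U_c$, Lemma 8 gives $z_0=0$ and $w_U\le(U/U_c)w_{U_c}$. The blow-up limit is then at most $(U/U_c)w_G$, so it is $0$. Proposition 7 gives (a).

If $U>U_c$ and $z_0=0$, the blow-up limit would be at least $(U/U_c)w_G$, contrary to Lemma 6. So $z_0>0$, and Proposition 5 gives (c). ∎

## 6. Proof of Theorem 2

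We construct a cavity hanging below a sphere. Minimize $J$ among axisymmetric $w\ge0$ in the shell $1<\rho<\frac32$ of $\mathbb R^5$, with $w=0$ on the inner sphere and $w=N$ on the outer sphere. Let $H=c(1-\rho^{-3})$ be the harmonic function with boundary values $0$ and $1$. Minimizers are subharmonic and satisfy $J(w)\le J(NH)$. Therefore
$$w\le NH,\qquad\|w-NH\|_{H^1}\le C, \tag{6.1}$$
with $C$ independent of $N$.

The minimum of two minimizers is a minimizer. So a minimizer $w$ with least integral lies below all the others.

For $\lambda>1$ close to $1$, the function $w^\lambda=\lambda^{-1/2}w(\lambda\,\cdot)$ minimizes $J$ in the rescaled shell. The function $\rho^{-1/2}H$ is increasing for $\rho^3<7$. So (6.1) gives $w\le w^\lambda$ on the boundary of the overlap of the two shells. In the overlap, replace $w$ by $\min(w,w^\lambda)$ and $w^\lambda$ by $\max(w,w^\lambda)$. This preserves the boundary values and the sum of the energies, so both new functions are minimizers. Hence $w\le w^\lambda$. Thus $\rho^{-1/2}w$ is nondecreasing along rays.

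Now rearrange $w$ on each sphere so that it is nondecreasing in the angle $\vartheta$ from the downward axis. This preserves the monotonicity along rays, and it does not increase the Dirichlet integral [3]. It does not increase the other term of $J$, because the weight $z_+/r^2$ is nonincreasing in $\vartheta$. We obtain a minimizer whose zero set off the axis is $\{0<\vartheta\le\vartheta_0(\rho)\}$, with $\vartheta_0$ nonincreasing.

This zero set is nonempty. Indeed $w\le CNs$ in $D_{s/8}((s,1+s))$, so (A2) applies for small $s$. Hence
$$z_0:=\sup\{\rho:\vartheta_0(\rho)>0\}>1 .$$

The free boundary is monotone in polar coordinates, so its length is bounded independently of $N$. If $z_0\ge5/4$, Lemma 3(ii) bounds $w$ in $B_{1/16}((0,9/8))$ independently of $N$. For large $N$ this contradicts (6.1). Fix such an $N$, so that $1<z_0<5/4$.

Near $(0,z_0)$ the free boundary is the completed graph of $\vartheta_0$. It is a single curve in $\{\rho\le z_0\}$ ending at $(0,z_0)$, and it is analytic off the axis by (A3). Lemma 3(iii) gives $r/(z_0-z)\to0$ along it. The velocity is bounded near $(0,z_0)$, by (A1) and interior estimates, as in Proposition 4. ∎
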